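\documentclass{article}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\buzz}[1]{\textbf{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\tr}{tr}
\newenvironment{proof}{\par\noindent{\bf Proof: }}{\nopagebreak\ \rule{1ex}{0.8em}\par\medskip}

\begin{document}

\title{Slide Graphs and Optimal Monotone Expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Slide graphs are random bipartite graphs whose edges
are covered by a small number of order-preserving maps. We show that they are
monotone expanders with optimal parameters. With $d$ maps on $n$ points, a
slide graph has degree $\Theta(d)$ and second singular value $O(\sqrt d)$, and
it expands every set of at most $n/d$ points by a factor of $\Omega(d)$.
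Earlier monotone expanders of constant degree rest on the work of Bourgain and
Yehudayoff on $\mathrm{SL}_2(\mathbb R)$ and guarantee a factor of only
$d^{\epsilon}$ for a small constant $\epsilon$; finding any probabilistic
construction was an open problem. Our proof is elementary, and for each fixed
$d$ it can be derandomized in polynomial time. This gives explicit dimension
expanders over every field whose expansion is proportional to their degree.
\end{abstract}


\section{Introduction}
\label{section-introduction}

A bipartite graph between two ordered sets of $n$ points is $d$-monotone if its
edges are covered by $d$ strictly increasing partial maps. A monotone expander
is such a graph in which every set of at most half of the left points has
noticeably more neighbors than members. These graphs connect several subjects.
Dvir and Shpilka~\cite{DS11} showed that they yield dimension expanders over
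every field. Dvir and Wigderson~\cite{DW10} observed that they yield expanders
with book embeddings on few pages, which answers a question of Galil, Kannan
and Szemer\'edi~\cite{GKS89} about the simulation of Turing machines.

Monotone expanders are unusual in that the probabilistic method has not been
able to produce them. The obvious random choices are too rigid at large scales.
For example, a map that pairs off two random subsets of equal size in order
stays close to the identity, so it hardly moves a long interval. Cyclic shifts
do move intervals, but they commute, and $\Omega(\log n)$ of them are needed.
Shifts give monotone expanders with $O(\log n)$ maps~\cite{DS11}, and a graph
product reduces this number to an iterated logarithm~\cite{DW10}. The lack of a
probabilistic existence proof is pointed out in both~\cite{DW10}
and~\cite{BY13}.

Bourgain~\cite{Bou09} and Bourgain and Yehudayoff~\cite{BY13} reached a
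constant number of maps by algebraic means. Their maps are M\"obius
transformations, and their analysis depends on a product theorem in
$\mathrm{SL}_2(\mathbb R)$. The result is a family of $d_1$ maps with expansion
factor $1+c$, for some large $d_1$ and small $c>0$. Composing these maps gives
$d$ maps that expand small sets by $d^{\epsilon}$, where
$\epsilon=\log(1+c)/\log d_1$. We know of no better trade-off in the
literature for $d$ independent of $n$. An unrestricted random graph of degree
$d$ expands small sets by $\Omega(d)$. This leaves two questions: whether
monotone expanders can be built at random, and whether monotonicity costs more
than a constant factor in expansion.


\subsection{Our approach}
\label{section-approach}

Our construction resembles the \buzz{skip graph} of Aspnes and Shah~\cite{AS03}, which also
has to reconcile order with expansion. A skip graph gives each node a random
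word, called its membership vector, and groups the nodes at level $k$ by the
first $k$ characters of their words. Each level thus brings fresh randomness to
one scale of the ordering. Expansion is proved by choosing, for each set, a
level whose scale suits that set. The price is that every node needs separate
pointers for each of about $\log n$ levels.

We also give each point a membership vector and assign each scale to its own
level, but we pack all of the levels into a single pointer. A membership vector
is read as a number, most significant character first, and a point is sent to
its own position plus this number. Nearby points share a long prefix. The
points that share the $k$-th character form a cell, and that character slides
the whole cell by a distance too small to reach the next one. The resulting map
preserves order, and yet it is random at every scale. We call a union of such
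maps a \buzz{slide graph}.

Slide graphs answer both questions. For all $n\ge d\ge d_0$, where $d_0$ is an
absolute constant, a slide graph is $d$-monotone and has left degree
$D=\Theta(d)$. With probability $1-O(1/d)$ its adjacency matrix is within
$O(\sqrt D)$ of the constant matrix in operator norm
(Theorem~\ref{theorem-spectral}), and then every set $A$ of left points has at
least
\[
\frac{|A|}{|A|/n+O(1/d)}
\]
neighbors (Corollary~\ref{corollary-expansion}). Both bounds are optimal up to
constant factors. A graph with these properties can also be found
deterministically in time $n^{O(\log d)}$ (Theorem~\ref{theorem-explicit}).

The analysis reveals the membership vectors one level at a time. The change in
the expected adjacency matrix at each level is a sum of independent terms of
mean zero, one for each edge of a graph on the cells. The characters of earlier
levels keep this graph free of short cycles, which lets us bound the change by
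$O(\sqrt D)$. Different levels act on nearly orthogonal subspaces, so these
bounds do not add up as the number of levels grows.

Section~\ref{section-slide-graphs} defines slide graphs.
Section~\ref{section-sparsity} studies cycles and walks among the cells, and
Section~\ref{section-expansion} proves the expansion bounds.
Section~\ref{section-algorithm} removes the randomness and
Section~\ref{section-applications} gives applications.
Section~\ref{section-related} describes related work, including the techniques
that we borrow, and Section~\ref{section-conclusion} lists some open problems.


\subsection{Model}
\label{section-model}

Write $[n]=\{0,\ldots,n-1\}$ and $\lg=\log_2$. Intervals of positions contain
only integers. A bipartite graph with both sides equal to $[n]$ is
\buzz{$d$-monotone} if there are $d$ strictly increasing partial maps $f$ from
$[n]$ to $[n]$ such that its edges are exactly the pairs $(x,f(x))$. We write
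$\Gamma(A)$ for the set of neighbors of a set $A$ of left vertices. The
adjacency matrix has a column for each left vertex and a row for each right
vertex, and $J$ is the all-ones matrix. All norms are Euclidean norms or the
corresponding operator norms. We assume throughout that $n\ge d\ge d_0$, with
$d_0$ sufficiently large.


\section{Slide graphs}
\label{section-slide-graphs}

Each level $k$ has a cell length $p_k$ and an amplitude $a_k$, which bounds how
far the cells of that level slide. To make room for the sliding, we spread the
$n$ left vertices along the integers and leave a gap of length $a_k$ at the end
of each cell. The ratios $a_k/p_k$ decrease quickly, so the gaps of all levels
together take up at most half of the space.

Let $a_1$ be the smallest power of two with $n/a_1\le d/4$, and let
$D=\lfloor n/a_1\rfloor$. Then $a_1\ge4$ and $d/16\le D\le d/4$. The other
parameters are defined in Table~\ref{table-parameters}.

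\begin{table}[ht]
\begin{center}
\begin{tabular}{|c|l|}
\hline
Parameter & Value\\
\hline
$\Lambda$ & the power of two with $4D\le\Lambda<8D$\\
\hline
$a_k$ & $\max\{1,\ a_1\Lambda^{4-4^k}\}$\\
\hline
$K$ & the largest $k$ with $a_k>1$\\
\hline
$p_k$ & $4a_1$ if $k=1$; \quad $\Lambda^{2k}a_k$ if $2\le k\le K$; \quad $1$ if $k>K$\\
\hline
\end{tabular}
\end{center}
\caption{The parameters of a slide graph.}
\label{table-parameters}
\end{table}

All of the $a_k$ and $p_k$ are powers of two, and
\begin{equation}
\label{eqn-ratio}
a_k/p_{k+1}=\Lambda^{3\cdot4^k-2k-2}\ge\Lambda^k\qquad(1\le k<K).
\end{equation}
Hence $p_{k+1}$ divides $a_k$, and $a_k$ divides $p_k$. A \buzz{block} at level
$k$ is an interval $[jp_k,(j+1)p_k)$ with $j\in\Z$.

Let $X$ consist of the first $n$ nonnegative integers $x$ that satisfy
$x\bmod p_k<p_k-a_k$ for all $1\le k\le K$. We identify $X$, in increasing
order, with the left side $[n]$. The conditions exclude at most a fraction
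$\frac14+\sum_{k\ge2}\Lambda^{-2k}\le\frac12$ of each level $1$ block. So $X$
lies in the first $\lceil 2n/p_1\rceil$ such blocks, whose total length is at
most $2n+p_1\le3n\le\Lambda a_1$.

A \buzz{cell} at level $k\le K$ is a level $k$ block that meets $X$. The number
$N_k$ of these cells satisfies
\begin{equation}
\label{eqn-cells}
N_k\le\Lambda a_1/a_k=\Lambda^{4^k-3}.
\end{equation}
Each cell at level $k+1$ is contained in one cell at level $k$, its
\buzz{parent}. We write $c_k(x)$ for the level $k$ cell that contains $x\in X$.

There are $D$ maps, indexed by \buzz{colors} $i\in[D]$. For each color $i$,
each level $k\le K$ and each cell $c$ at level $k$, choose a \buzz{character}
\[
s(i,c)\in\{0,\ a_{k+1},\ 2a_{k+1},\ \ldots,\ a_k-a_{k+1}\}
\]
independently and uniformly at random. The \buzz{membership vector} of $x$ in
color $i$ is the word $s(i,c_1(x)),\ldots,s(i,c_K(x))$. Define
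\[
\varphi_i(x)=x+ia_1+\sum_{k=1}^K s(i,c_k(x)).
\]
The \buzz{slide graph} joins each $x\in X$ to $\varphi_i(x)\bmod n$, for every
color $i$. Since $a_{K+1}=1$, the characters of $x$ at levels $k,\ldots,K$ add
up to a uniformly random element of $[0,a_k)$. Each single point therefore sees
one uniformly random neighbor in each of $D$ consecutive intervals.

For a cell $c$ at level $k$, let $t(i,c)$ be $ia_1$ plus the sum of the color
$i$ characters of the ancestors of $c$ at levels $1,\ldots,k-1$. The interval
$I(i,c)=c+t(i,c)$ is the \buzz{slot} of $c$ in color $i$. The slots at level
$k$ depend only on characters at levels less than $k$.

\begin{lemma}
\label{lemma-monotone}
The following hold for every choice of characters.
\begin{enumerate}
\item If $C$ is the parent of $c$, then $I(i,c)\subseteq I(i,C)$.
\item Distinct cells at the same level have disjoint slots in color $i$.
\item The slide graph is $d$-monotone, and every left vertex has exactly $D$
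neighbors.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C$ be at level $k$. Since $c$ meets $X$ and $p_{k+1}$ divides $p_k-a_k$,
the cell $c$ avoids the last $a_k$ positions of $C$. Now
$t(i,c)=t(i,C)+s(i,C)$ with $0\le s(i,C)<a_k$, which gives the first claim.

The second claim follows by induction on the level. Cells at level $1$, or
cells with a common parent, are translated by the same amount. Cells with
different parents have slots inside disjoint slots.

For the third claim, let $x<y$ be in $X$. If they share a cell at every level,
then $\varphi_i$ moves them by the same amount. Otherwise, let $k$ be the first
level at which their cells differ. Then $y-x>a_k$ by the definition of $X$,
while the amounts by which they are moved differ by less than $a_k$. So
$\varphi_i$ is strictly increasing. We also have
$\varphi_i(x)-x\in[ia_1,(i+1)a_1)$ and $Da_1\le n$. Thus the $D$ values
$\varphi_i(x)$ are distinct modulo $n$ and lie in $[0,4n)$. Splitting each
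$\varphi_i$ according to $\lfloor\varphi_i(x)/n\rfloor$ gives $4D\le d$
strictly increasing partial maps.
\end{proof}


\section{Local sparsity}
\label{section-sparsity}

Even the last level has far fewer cells than points, so there is not enough
randomness for a union bound over all sets of points. We will use the trace
method instead. For this we need to know that the way slots overlap is locally
like a tree, and we need a bound on the number of closed walks in such a graph.


\subsection{Short cycles}
\label{section-cycles}

A \buzz{trail} of length $L\ge1$ at level $k$ consists of level $k$ cells
$C_0,\ldots,C_L$ and a sequence of colors $i_1,j_1,\ldots,i_L,j_L$ such that
\begin{itemize}
\item all of the colors are congruent modulo $4$, and consecutive colors in the
sequence are different;
\item $I(i_u,C_{u-1})$ meets $I(j_u,C_u)$ for each $1\le u\le L$.
\end{itemize}
The trail is \buzz{closed} if $C_L=C_0$. We call level $k$ \buzz{sparse} if it
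has no closed trail of length at most $2^{k-1}$. Level $1$ is always sparse,
because two slots of the same cell in different congruent colors are offset by
at least $4a_1=p_1$.

The characters at level $k$ will double the length of the shortest closed
trail. For $k<K$, call a closed trail at level $k$ \buzz{dangerous} if its
length $L$ is at most $2^k$ and
\begin{equation}
\label{eqn-dangerous}
\left|\sum_{u=1}^{L}
\bigl(t(i_u,C_{u-1})+s(i_u,C_{u-1})-t(j_u,C_u)-s(j_u,C_u)\bigr)\right|
<Lp_{k+1}.
\end{equation}
Let $W_k$ be the number of dangerous trails at level $k$, and let $W_K=0$.

\begin{lemma}
\label{lemma-trails}
Let $k<K$. If $W_k=0$, then level $k+1$ is sparse. If the characters at levels
less than $k$ are fixed so that level $k$ is sparse, then
$\E[W_k]\le\Lambda^{-k}$.
\end{lemma}
\begin{proof}
Consider a closed trail of length $L\le2^k$ at level $k+1$. By
Lemma~\ref{lemma-monotone}, replacing each cell by its parent gives a closed
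trail at level $k$. In each step of the original trail, the left ends of the
two slots differ by less than $p_{k+1}$. When we add these $L$ differences, the
positions of the cells cancel because the trail is closed. What remains is the
sum in~(\ref{eqn-dangerous}) for the trail of parents, which is therefore
dangerous. This proves the first claim.

Now suppose that level $k$ is sparse, and fix a closed trail at that level of
length $L\le2^k$. Then $L\ge2$. Let $v=\lfloor L/2\rfloor$. Every index
$u\in\{0,\ldots,L\}$ is within $2^{k-1}$ of $v$, and a contiguous part of a
trail is a trail, so $C_u\ne C_v$ whenever $u\ne v$. As $j_v\ne i_{v+1}$, the
character $s(j_v,C_v)$ occurs exactly once in~(\ref{eqn-dangerous}). It has
$a_k/a_{k+1}$ equally likely values, spaced $a_{k+1}$ apart. Given the other
characters, at most $2Lp_{k+1}/a_{k+1}$ of them
satisfy~(\ref{eqn-dangerous}). So the trail is dangerous with probability at
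most $2Lp_{k+1}/a_k$.

A slot meets at most two slots of any one color at its own level. Hence there
are at most $N_k(2D^2)^L\le N_k(\Lambda^2/8)^L$ trails of length $L$.
Using~(\ref{eqn-ratio}), (\ref{eqn-cells}) and $\sum_{L\ge1}2L8^{-L}<1$, we get
\[
\E[W_k]\le N_k\,\Lambda^{2^{k+1}}\,\frac{p_{k+1}}{a_k}
\le\Lambda^{-2\cdot4^k+2^{k+1}+2k-1}\le\Lambda^{-k}.
\]
\end{proof}

We record the overlaps at level $k$ in a bipartite graph $H_k$. Its left
vertices are the pairs $(\kappa,c)$ with $\kappa\in[4]$ and $c$ a level $k$
cell. For each color $i$ and level $k$ cell $c$ there is an edge $e=(i,c)$.
Let $w(e)$ be the level $k$ block that contains the left end of the slot
$I(i,c)$. The edge $e$ joins $(i\bmod4,\,c)$ to the right vertex
$(i\bmod4,\,w(e))$. We abbreviate $s(i,c)$ and $t(i,c)$ to $s(e)$ and $t(e)$.

\begin{lemma}
\label{lemma-girth}
Edges of the same color have different blocks $w(e)$, and $H_k$ has maximum
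degree at most $D$. If level $k$ is sparse, then $H_k$ has no parallel edges
and no cycle of length at most $2^k$.
\end{lemma}
\begin{proof}
Slots of one color are disjoint and have length $p_k$, so their left ends lie
in different blocks. Thus the edges at any vertex have distinct colors. Two
slots whose left ends lie in the same block must meet. It follows that a cycle
of length $2L$ gives a closed trail of length $L$, where we count a pair of
parallel edges as a cycle of length $2$.
\end{proof}


\subsection{Counting walks}
\label{section-walks}

Call a walk \buzz{redundant} if it traverses no edge exactly once. There can be
as many as $D^{2q}$ walks of length $2q$ from a vertex of a graph of degree
$D$. We show that only about the square root of this number are closed and
redundant, provided that either $q$ is small or the girth exceeds $2\lg q$.

\begin{lemma}
\label{lemma-walks}
Let $H$ be a simple graph of maximum degree at most $D$, let $z$ be a vertex,
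and let $q\ge1$. Suppose that either
\begin{enumerate}
\item[(a)] $q^3\le D$, or
\item[(b)] $H$ has no cycle of length at most $2r$, for some integer $r\ge1$
with $2^r\ge q$.
\end{enumerate}
Then there are at most $(2^{12}D)^q$ redundant closed walks of length $2q$ that
start at $z$.
\end{lemma}
\begin{proof}
The edges used by such a walk form a connected graph $F$ that contains $z$ and
has at most $q$ edges. We will weight the edges of each possible $F$, use the
weights to count the walks with edge set $F$, and then sum over $F$.

Split $F$ into a spanning tree $F_1$, rooted at $z$, and a set $F_2$ of
remaining edges. In case (b) we can arrange that $F_2$ is a forest. Indeed, a
subgraph of minimum degree $3$ would contain a tree with at least
$3\cdot2^{r-1}>q$ edges. So every subgraph of $F$ has a vertex of degree at
most $2$, and removing such vertices one at a time splits $F$ into two forests.
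Moving edges from the second forest to the first makes the first a spanning
tree. In this case we also pick a root in each component of $F_2$.

In a rooted forest, give the edge from $v$ to one of its children the weight
$\theta_e=b_v^{-1/2}$, where $b_v$ is the number of children of $v$. The
weighted adjacency matrix of the forest has norm at most $2$, since
\[
\sum_{u\text{ child of }v}2b_v^{-1/2}|x_vx_u|
\le\sum_{u\text{ child of }v}\bigl(x_v^2/b_v+x_u^2\bigr)\le2\norm{x}^2 .
\]
Use these weights on $F_1$, and in case (b) also on $F_2$. In case (a), give
every edge of $F_2$ the weight $1/q$, so that its weighted adjacency matrix has
norm at most $1$. In both cases all weights are at least $D^{-1/2}$, and the
weighted adjacency matrix of $F$ has norm at most $4$.

Let the weight of a walk be the product of the weights of its steps. The closed
walks of length $2q$ from $z$ in $F$ have total weight at most $4^{2q}$. If $F$
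has $m$ edges, a walk that uses each of them at least twice has weight at least
$D^{-(q-m)}\prod_{e\in F}\theta_e^2$. So the number of such walks is at most
\begin{equation}
\label{eqn-walks}
(16D)^q\prod_{e\in F}\frac1{D\theta_e^2}.
\end{equation}

It remains to sum the product in~(\ref{eqn-walks}). A rooted forest contributes
the factor $\prod_v(b_v/D)^{b_v}$, with $0^0=1$. A given vertex has at most
$\binom D{b}\le(3D/b)^{b}$ possible sets of $b$ children. A rooted tree with
$m_1$ edges has at most $4^{m_1}$ possible sequences of child counts in
breadth-first order, and it is determined by choosing the sets of children in
this order. Thus the factors of all choices of $F_1$ add up to at most
$\sum_{m_1=0}^q12^{m_1}\le13^q$.

Now fix $F_1$, which has at most $q+1$ vertices. In case (b), there are at most
$\binom{2q+1}q\le4^q$ ways to assign child counts for $F_2$ to these vertices.
So the factors of all choices of $F_2$ add up to at most $4^q3^q=12^q$. In case
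(a), $F_2$ is a subset of a set of at most $q^2$ pairs of vertices, and each
of its edges contributes $q^2/D$. These factors add up to at most
$(1+q^2/D)^{q^2}\le\exp(q)\le12^q$. The number of walks is therefore at most
$(16\cdot13\cdot12\,D)^q\le(2^{12}D)^q$.
\end{proof}


\section{Expansion}
\label{section-expansion}

We work with operators on $\ell^2(\Z)$. Let $\tau_y$ be translation by $y$, let
$U_a=\frac1a\sum_{y=0}^{a-1}\tau_y$, and let $\Pi_c$ set a function to zero
outside $c$. For an edge $e=(i,c)$ of $H_k$, define
\[
Y_e=U_{a_{k+1}}\tau_{s(e)}-U_{a_k},
\qquad\text{and let}\qquad
\Delta_k=\sum_{e=(i,c)\in H_k}Y_e\,\tau_{t(e)}\,\Pi_c .
\]
Averaging over the character $s(e)$ gives $\E[Y_e]=0$. The term of $\Delta_k$
for $e$ produces functions supported on $I(i,c)+[0,a_k)$. This set lies in the
union of $w(e)$ and the next two level $k$ blocks, which we call $w(e)^+$.

The operator $\Delta_k$ is the change in the expected adjacency operator when
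level $k$ is revealed. The first lemma makes this precise.

\begin{lemma}
\label{lemma-telescope}
The adjacency matrix $B$ of the slide graph satisfies
\[
\norm{B-\frac DnJ}\le2\norm{\sum_{k=1}^K\Delta_k}+3 .
\]
\end{lemma}
\begin{proof}
For $0\le k\le K$, define $T_k:\ell^2(X)\to\ell^2([0,4n))$ by sending the unit
vector at $x$ to the sum, over all colors $i$, of the uniform distribution on
\[
x+ia_1+\sum_{j=1}^ks(i,c_j(x))+[0,a_{k+1}).
\]
Then $T_k-T_{k-1}$ is the restriction of $\Delta_k$ to $\ell^2(X)$. Let
$R:\ell^2([0,4n))\to\ell^2([n])$ add up the entries in each residue class
modulo $n$. We have $\norm R=2$ and $B=RT_K$, so
$\norm{B-RT_0}\le2\norm{\sum_k\Delta_k}$.

The column of $RT_0$ for $x$ equals $1/a_1$ on the residues of $x+[0,Da_1)$ and
vanishes on the other $n-Da_1<a_1$ residues. Since $X\subseteq[0,3n)$, the
nonnegative matrix $J/a_1-RT_0$ has column sums at most $1$ and row sums at
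most $3$. Its norm is thus at most $\sqrt3$. Finally,
$\norm{J/a_1-(D/n)J}=n/a_1-D<1$.
\end{proof}

We first bound each $\Delta_k$ separately, and then show that their sum is not
much larger than the largest of them.


\subsection{A single level}
\label{section-single}

For $\xi\in[-\frac12,\frac12]$, put $\zeta=\exp(2\pi\sqrt{-1}\,\xi)$, and let
$\hat f(\xi)=\sum_yf(y)\zeta^y$. The operator $Y_e\tau_{t(e)}$ multiplies
$\hat f(\xi)$ by
\[
z_e(\xi)=\zeta^{t(e)}\left(
\frac{\zeta^{s(e)}}{a_{k+1}}\sum_{y=0}^{a_{k+1}-1}\zeta^y
-\frac1{a_k}\sum_{y=0}^{a_k-1}\zeta^y\right).
\]
Let $Z_k(\xi)$ be the adjacency matrix of $H_k$ with weight $z_e(\xi)$ on the
edge $e$. Let $\Xi_k$ be the set of multiples $\xi$ of $1/(8Dn)$ with
$|\xi|\le\min\{\frac12,D/a_{k+1}\}$.

\begin{lemma}
\label{lemma-fourier}
$\norm{\Delta_k}\le7\left(2+\max_{\xi\in\Xi_k}\norm{Z_k(\xi)}\right)$.
\end{lemma}
\begin{proof}
Let $f$ and $g$ be unit vectors. Attach the function $f_c=\Pi_cf$ to each left
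vertex $(\kappa,c)$ of $H_k$, and the function $g_w=\Pi_{w^+}g$ to each right
vertex $(\kappa,w)$. The squared norms of these functions add up to at most $4$
on the left and at most $12$ on the right. By Parseval's identity and the
Cauchy--Schwarz inequality,
\[
|\langle g,\Delta_kf\rangle|
=\left|\int_{-1/2}^{1/2}\sum_{e=(i,c)}
\overline{\hat g_{w(e)}(\xi)}\,z_e(\xi)\,\hat f_c(\xi)\,d\xi\right|
\le\sqrt{48}\,\sup_\xi\norm{Z_k(\xi)}.
\]

We now reduce the supremum to $\Xi_k$. If all weights on the edges of $H_k$
have modulus at most $\eta$, the weighted adjacency matrix has norm at most
$D\eta$. Summing the two geometric series gives
$|z_e(\xi)|\le1/(a_{k+1}|\xi|)$. So $\norm{Z_k(\xi)}\le1$ whenever
$|\xi|\ge D/a_{k+1}$. Any other $\xi$ is within $1/(8Dn)$ of some
$\xi'\in\Xi_k$. The function $z_e$ is a polynomial in $\zeta$ of degree less
than $t(e)+a_k\le n$, and the absolute values of its coefficients add up to at
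most $2$. Its derivative in $\xi$ thus has modulus at most $4\pi n$, and
$\norm{Z_k(\xi)-Z_k(\xi')}\le D\cdot4\pi n/(8Dn)<2$.
\end{proof}

We collect everything that can go wrong at level $k$ in one nonnegative random
variable. Let $q=q_k=5\cdot4^k\lg\Lambda$, and define
\begin{equation}
\label{eqn-potential}
\Psi_k=W_k+(2^{16}D)^{-q}\sum_{\xi\in\Xi_k}
\tr\bigl((Z_k(\xi)^*Z_k(\xi))^q\bigr).
\end{equation}

\begin{lemma}
\label{lemma-potential}
Fix the characters at levels less than $k$, and suppose that level $k$ is
sparse. Then $\E[\Psi_k]\le2\Lambda^{-k}$. If $\Psi_k<1$, then
$\norm{\Delta_k}\le1800\sqrt D$, and level $k+1$ is sparse if $k<K$.
\end{lemma}
\begin{proof}
The graph $H_k$ is fixed, and it is simple by Lemma~\ref{lemma-girth}. We check
that Lemma~\ref{lemma-walks} applies to it. If $k\ge6$ and $4^k\ge\lg\Lambda$,
then $q\le2^{4k+3}\le2^{2^{k-1}}$, and condition (b) holds with $r=2^{k-1}$.
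Otherwise $q\le5\max\{4^5,\lg\Lambda\}\lg\Lambda$. Since $\Lambda<8D$ and $D$
is sufficiently large, condition (a) holds.

Each trace in~(\ref{eqn-potential}) is a sum over the closed walks of length
$2q$ that start at a left vertex. The term for a walk is a product with one
factor $z_e(\xi)$ or $\overline{z_e(\xi)}$ for each step. The $z_e(\xi)$ are
independent, have mean zero, and have modulus at most $2$. So a walk that is
not redundant contributes zero to the expectation, and any other walk
contributes at most $4^q$.

There are $4N_k\le\Lambda^{4^k-2}$ left vertices. Using $n\le\Lambda a_1/3$, we
also have $|\Xi_k|\le16D^2n/a_{k+1}+1\le\Lambda^{4^{k+1}-1}$. The product of
these two numbers is at most $\Lambda^{5\cdot4^k}=2^q$. By
Lemmas~\ref{lemma-trails} and~\ref{lemma-walks},
\[
\E[\Psi_k]\le\Lambda^{-k}
+\frac{2^q\cdot4^q\cdot(2^{12}D)^q}{(2^{16}D)^q}
=\Lambda^{-k}+2^{-q}\le2\Lambda^{-k}.
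\]

Suppose that $\Psi_k<1$. Then $W_k=0$, so the next level, if any, is sparse.
Each trace is at least $\norm{Z_k(\xi)}^{2q}$, so
$\norm{Z_k(\xi)}<256\sqrt D$ for all $\xi\in\Xi_k$. Lemma~\ref{lemma-fourier}
gives $\norm{\Delta_k}\le7(2+256\sqrt D)\le1800\sqrt D$.
\end{proof}


\subsection{Combining the levels}
\label{section-combining}

The number of levels grows with $n$, so we cannot afford the triangle
inequality. However, $\Delta_k$ nearly annihilates functions that are constant
on level $k$ blocks, because it moves them only slightly. It also nearly
annihilates functions that oscillate much faster than $a_{k+1}$, because it
averages them out. Each level therefore has its own range of scales.

\begin{lemma}
\label{lemma-orthogonal}
For every choice of characters,
$\norm{\sum_{k=1}^K\Delta_k}\le2\max_k\norm{\Delta_k}+1$.
\end{lemma}
\begin{proof}
Let $V_k$ be the orthogonal projection that replaces a function by its average
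on each level $k$ block. The ranges of these projections increase with $k$, and
$V_k$ is the identity for $k>K$. Put $Q_1=V_3$ and $Q_k=V_{k+2}-V_k$ for
$k\ge2$. The projections $Q_k$ with $k$ odd are mutually orthogonal, and so are
those with $k$ even. Hence
\[
\norm{\sum_kQ_k\Delta_kQ_k}\le2\max_k\norm{\Delta_k},
\]
and it suffices to show that $\sum_k\norm{\Delta_k-Q_k\Delta_kQ_k}\le1$. Fix
$k$ and an edge $e$ of $H_k$, and let $Y$ be $Y_e$ or its adjoint.

First let $k\ge2$, and let $g$ be constant on level $k$ blocks, with value
$g_j$ on the $j$-th block. For $0\le y<a_k$ we have
\[
\norm{\tau_yg-g}^2=y\sum_j|g_j-g_{j-1}|^2\le\frac{4a_k}{p_k}\norm g^2
=4\Lambda^{-2k}\norm g^2 .
\]
The operator $Y$ is an average of differences $\tau_y-\tau_{y'}$ with
$|y-y'|<a_k$. Therefore $\norm{YV_k}\le2\Lambda^{-k}$.

Next let $k+2\le K$. On a block of length $p=p_{k+2}$, each value of a function
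$g$ differs from the average by at most the sum of the absolute differences
between consecutive values in the block. By Cauchy--Schwarz,
$\norm{(1-V_{k+2})g}\le p\norm{(1-\tau_1)g}$. Also
$(1-\tau_1)U_a=(1-\tau_a)/a$ has norm at most $2/a$. The operator $Y$ is the
difference of a translate of $U_{a_{k+1}}$ and a translate of $U_{a_k}$, so
by~(\ref{eqn-ratio}),
\[
\norm{(1-V_{k+2})Y}\le4p_{k+2}/a_{k+1}\le4\Lambda^{-(k+1)}.
\]
This bound also holds for $k+2>K$, when the left side is zero.

Together with their adjoints, these estimates show that $(1-Q_k)Y_e$ and
$Y_e(1-Q_k)$ have norm at most $\eta_k$, where $\eta_1=4\Lambda^{-2}$ and
$\eta_k=2\Lambda^{-k}+4\Lambda^{-(k+1)}$ for $k\ge2$.

The projection $Q_k$ commutes with $\Pi_c$ for every level $k$ block $c$, and
$Y_e$ commutes with translations. So in each of $(1-Q_k)\Delta_k$ and
$\Delta_k(1-Q_k)$, the term for $e=(i,c)$ has norm at most $\eta_k$, depends
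only on the input on $c$, and has output supported on $w(e)^+$. For a fixed
color the cells $c$ are disjoint, and by Lemma~\ref{lemma-girth} each position
lies in at most three of the sets $w(e)^+$. The terms of one color thus add up
to an operator of norm at most $\sqrt3\,\eta_k$. Summing over the colors and
the levels gives
\[
\sum_k\norm{\Delta_k-Q_k\Delta_kQ_k}
\le\sum_k\bigl(\norm{(1-Q_k)\Delta_k}+\norm{\Delta_k(1-Q_k)}\bigr)
\le2\sqrt3\,D\cdot12\Lambda^{-2}\le1 .
\]
\end{proof}

The main theorem now follows by revealing the levels in order.

\begin{theorem}
\label{theorem-spectral}
There is a constant $d_0$ such that the following holds for all $n\ge d\ge d_0$.
The slide graph is $d$-monotone, and all of its left vertices have the same
degree $D$, where $d/16\le D\le d/4$. With probability at least $1-1/D$, its
adjacency matrix $B$ satisfies
\begin{equation}
\label{eqn-main}
\norm{B-\frac DnJ}\le2^{13}\sqrt D .
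\end{equation}
\end{theorem}
\begin{proof}
The first claim is part of Lemma~\ref{lemma-monotone}. Level $1$ is sparse. By
Lemma~\ref{lemma-potential}, level $k$ is sparse whenever
$\Psi_1,\ldots,\Psi_{k-1}$ are all less than $1$. Conditioned on this event,
Markov's inequality gives $\Psi_k\ge1$ with probability at most
$2\Lambda^{-k}$. So all of the $\Psi_k$ are less than $1$, except with
probability at most $2/(\Lambda-1)\le1/D$. In that case
Lemmas~\ref{lemma-telescope}, \ref{lemma-potential} and~\ref{lemma-orthogonal}
bound the left side of~(\ref{eqn-main}) by
$2(3600\sqrt D+1)+3\le2^{13}\sqrt D$.
\end{proof}

Vertex expansion follows by the standard argument of Tanner~\cite{Tan84}.

\begin{corollary}
\label{corollary-expansion}
If~(\ref{eqn-main}) holds, then every set $A$ of left vertices satisfies
\[
|\Gamma(A)|\ge\frac{|A|}{|A|/n+2^{30}/d}.
\]
In particular, $|\Gamma(A)|\ge2^{-31}d\,|A|$ when $|A|\le n/d$. If
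$d\ge2^{32}$, then also $|\Gamma(A)|\ge\frac43|A|$ when $|A|\le n/2$.
\end{corollary}
\begin{proof}
Let $A$ be nonempty and let $y=B\mathbf 1_A$. This vector is supported on
$\Gamma(A)$ and its entries add up to $D|A|$. Its component orthogonal to the
constant vectors is $(B-\frac DnJ)\mathbf 1_A$. Hence
$\norm y^2\le D^2|A|^2/n+2^{26}D|A|$. By Cauchy--Schwarz,
$|\Gamma(A)|\ge D^2|A|^2/\norm y^2$. Now use $D\ge d/16$.
\end{proof}

Neither bound can be improved by more than a constant factor. Any $d$-monotone
graph has $|\Gamma(A)|\le\min\{d|A|,n\}$. In any simple bipartite graph of left
degree $D\le n/4$, each column of $B-\frac DnJ$ has squared norm
$D-D^2/n\ge3D/4$.


\section{A deterministic algorithm}
\label{section-algorithm}

The analysis uses the randomness at level $k$ only to make $\Psi_k$ less than
$1$. We can achieve this by the method of conditional expectations. For
$k=1,\ldots,K$ in turn, the algorithm does the following.
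\begin{enumerate}
\item Compute the slots at level $k$ and the graph $H_k$.
\item Go through the characters at level $k$ in any order. For each possible
value of the current character, compute the conditional expectation of $\Psi_k$
to within $n^{-4}$, treating the later characters as random. Keep the value
with the smallest estimate.
\end{enumerate}

\begin{theorem}
\label{theorem-explicit}
For all $n\ge d\ge d_0$, a slide graph that satisfies~(\ref{eqn-main}) can be
constructed deterministically in time $n^{O(\log d)}$.
\end{theorem}
\begin{proof}
Suppose inductively that level $k$ is sparse. It has $DN_k\le n^2$ characters,
and each choice increases the conditional expectation by at most $2n^{-4}$. By
Lemma~\ref{lemma-potential}, we end with
$\Psi_k\le2\Lambda^{-k}+2n^{-2}<1$. So the induction continues,
and~(\ref{eqn-main}) follows as in Theorem~\ref{theorem-spectral}.

For the running time, $a_K>1$ implies $\Lambda^{4^K-4}\le n$. Since
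$\Lambda\le2n$, we get $q_k=O(\log n)$ for every $k\le K$. Each character has
at most $n$ possible values.

The traces in~(\ref{eqn-potential}) expand into at most
$2^qD^{2q}=n^{O(\log d)}$ terms. The conditional expectation of a term is a
product over the distinct edges of its walk, and each factor is an average over
at most $n$ values of one character. Each term has modulus at most $4^q$, so
arithmetic with a polylogarithmic number of bits gives the required accuracy.

The count in Lemma~\ref{lemma-trails} shows that at most
$N_k\Lambda^{2^{k+1}}\le2^q$ trails can contribute to $W_k$. For each of them,
the sum in~(\ref{eqn-dangerous}) is a constant plus a sum of $O(\log n)$
independent integer variables of polynomial size. We can compute its
distribution exactly by convolution.
\end{proof}


\section{Applications}
\label{section-applications}

A \buzz{dimension expander} is a family of linear maps on $\mathbb F^n$ under
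which the images of any subspace of small dimension span a subspace of larger
dimension. A family of $d$ maps is \buzz{degree-proportional}~\cite{GRX21} if
it multiplies dimensions by $\Omega(d)$ for all subspaces of dimension up to
$\Omega(n/d)$. The reduction of Dvir and Shpilka~\cite{DS11}, which we repeat
for completeness, turns slide graphs into such families.

\begin{corollary}
\label{corollary-dimension}
For each fixed $d\ge d_0$ there is a deterministic polynomial-time algorithm
that, given $n\ge d$ in unary, outputs $n\times n$ matrices $L_1,\ldots,L_d$
with entries in $\{0,1\}$ and the following property. For every field
$\mathbb F$ and every subspace $V$ of $\mathbb F^n$,
\[
\dim(L_1V+\cdots+L_dV)\ge\frac{\dim V}{(\dim V)/n+2^{30}/d}.
\]
\end{corollary}
\begin{proof}
Let $f_1,\ldots,f_d$ be the partial maps of the graph in
Theorem~\ref{theorem-explicit}. Let $L_j$ send the basis vector with index $x$
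to the basis vector with index $f_j(x)$, or to zero if $f_j(x)$ is undefined.
The leading index of a nonzero vector is the largest index at which it is
nonzero. By Gaussian elimination, the set $A$ of leading indices of vectors in
$V$ has size $\dim V$. If $v\in V$ has leading index $x$ and $f_j(x)$ is
defined, then $L_jv$ has leading index $f_j(x)$, because $f_j$ is strictly
increasing. So $\sum_jL_jV$ has dimension at least $|\Gamma(A)|$, and
Corollary~\ref{corollary-expansion} applies.
\end{proof}

Slide graphs also have good linear layouts, as all monotone graphs
do~\cite{DW10,DSW16}. List the left vertices in increasing order, followed by
the right vertices in decreasing order. Two edges of the same increasing map
never cross, so this is a book embedding with $d$ pages. Thus there are
arbitrarily large bipartite graphs with page number $O(D)$ and left degree $D$
that meet the Ramanujan bound on the second singular value up to a constant
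factor.


\section{Related Work}
\label{section-related}

Skip graphs~\cite{AS03} extend the skip lists of Pugh~\cite{Pug90}. Aspnes and
Shah prove an expansion ratio of $\Omega(1/\log n)$ using $O(\log n)$ pointers
per node. From their paper we take the term ``membership vector'', and both
structures let each level account for one scale; our proofs do not use their
theorems. The main difference is in how prefixes are shared. In a skip graph the
vectors are independent and a common prefix defines a list. In a slide graph
the prefixes are shared by intervals, which is what makes a single pointer both
monotone and random at all scales.

The closest earlier result is that of Bourgain and Yehudayoff~\cite{BY13}. They
also split functions by scale and bound an averaging operator on each scale,
and Lemma~\ref{lemma-orthogonal} is an argument of the same Littlewood--Paley
type. They obtain the bound at each scale from growth in
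$\mathrm{SL}_2(\mathbb R)$, where we use fresh characters. Their approach was
extended to other Lie groups by Boutonnet, Ioana and Salehi
Golsefidy~\cite{BIS17}. Dujmovi\'c, Sidiropoulos and Wood~\cite{DSW16} used it
to construct bipartite expanders that are $3$-monotone. That result minimizes
the number of maps, whereas ours maximizes the expansion for a given large
number of maps.

Building an expander by repeated random refinement is an idea of Bilu and
Linial~\cite{BL06}, who also derandomize their construction with a trace
estimate. One level of a slide graph resembles a random cyclic lift. The
Fourier reduction in Lemma~\ref{lemma-fourier} follows the analysis of such
lifts by Agarwal, Chandrasekaran, Kolla and Madan~\cite{ACKM19} and by
Jeronimo, Mittal, O'Donnell, Paredes and Tulsiani~\cite{JMOPT22}. A cyclic lift
does not preserve order, since it wraps each fiber around; short slides into
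reserved gaps avoid this. Counting redundant walks goes back to F\"uredi and
Koml\'os~\cite{FK81}. Mohanty, O'Donnell and Paredes~\cite{MOP20} showed that
tree-like neighborhoods of very small radius suffice for the trace method in
bounded degree. Lemma~\ref{lemma-walks} is a simple estimate of this kind, with
a worse constant than theirs.

Lubotzky and Zelmanov~\cite{LZ08} constructed dimension expanders in
characteristic zero. Over large finite fields, Forbes and
Guruswami~\cite{FG15} obtained expansion $\Omega(\sqrt d)$. Guruswami, Resch
and Xing~\cite{GRX21} obtained lossless dimension expanders over fields of size
$\Omega(n)$, and degree-proportional ones over fields of size $n^{\delta}$.
Corollary~\ref{corollary-dimension} is not lossless, but it has no condition on
the field, and the same matrices work for all fields at once.


\section{Conclusion}
\label{section-conclusion}

Slide graphs show that monotone expanders can be built at random, and that
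requiring monotonicity costs only a constant factor in both spectral and vertex
expansion. The construction needs nothing more than independent characters
attached to a hierarchy of intervals, and for fixed degree these characters can
be found in polynomial time.

Our constants are very large, and we have not tried to reduce them. It would be
interesting to know whether $d$ monotone maps can expand all small sets by a
factor of $(1-\epsilon)d$. This is beyond the reach of the spectral method, and
it would give lossless dimension expanders over every field. We would also like
a construction in which the neighbors of a point can be computed in
polylogarithmic time, and a deterministic algorithm whose exponent does not
grow with $d$.


\begin{thebibliography}{JMOPT22}

\bibitem[ACKM19]{ACKM19}
N.~Agarwal, K.~Chandrasekaran, A.~Kolla, and V.~Madan.
On the expansion of group-based lifts.
{\em SIAM Journal on Discrete Mathematics}, 33(3), 2019.

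\bibitem[AS03]{AS03}
J.~Aspnes and G.~Shah.
Skip graphs.
In {\em Proc.\ SODA}, 2003. Full version: arXiv:cs/0306043.

\bibitem[BIS17]{BIS17}
R.~Boutonnet, A.~Ioana, and A.~Salehi Golsefidy.
Local spectral gap in simple Lie groups and applications.
{\em Inventiones Mathematicae}, 208, 2017.

\bibitem[BL06]{BL06}
Y.~Bilu and N.~Linial.
Lifts, discrepancy and nearly optimal spectral gap.
{\em Combinatorica}, 26(5), 2006.

\bibitem[Bou09]{Bou09}
J.~Bourgain.
Expanders and dimensional expansion.
{\em Comptes Rendus Math\'ematique}, 347, 2009.

\bibitem[BY13]{BY13}
J.~Bourgain and A.~Yehudayoff.
Expansion in $\mathrm{SL}_2(\mathbb R)$ and monotone expanders.
{\em Geometric and Functional Analysis}, 23(1), 2013.

\bibitem[DS11]{DS11}
Z.~Dvir and A.~Shpilka.
Towards dimension expanders over finite fields.
{\em Combinatorica}, 31(3), 2011.

\bibitem[DSW16]{DSW16}
V.~Dujmovi\'c, A.~Sidiropoulos, and D.~R. Wood.
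Layouts of expander graphs.
{\em Chicago Journal of Theoretical Computer Science}, 2016.

\bibitem[DW10]{DW10}
Z.~Dvir and A.~Wigderson.
Monotone expanders: constructions and applications.
{\em Theory of Computing}, 6, 2010.

\bibitem[FG15]{FG15}
M.~A. Forbes and V.~Guruswami.
Dimension expanders via rank condensers.
In {\em Proc.\ APPROX/RANDOM}, 2015.

\bibitem[FK81]{FK81}
Z.~F\"uredi and J.~Koml\'os.
The eigenvalues of random symmetric matrices.
{\em Combinatorica}, 1(3), 1981.

\bibitem[GKS89]{GKS89}
Z.~Galil, R.~Kannan, and E.~Szemer\'edi.
On nontrivial separators for $k$-page graphs and simulations by
nondeterministic one-tape Turing machines.
{\em Journal of Computer and System Sciences}, 38(1), 1989.

\bibitem[GRX21]{GRX21}
V.~Guruswami, N.~Resch, and C.~Xing.
Lossless dimension expanders via linearized polynomials and subspace designs.
{\em Combinatorica}, 41, 2021.

\bibitem[JMOPT22]{JMOPT22}
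F.~G. Jeronimo, T.~Mittal, R.~O'Donnell, P.~Paredes, and M.~Tulsiani.
Explicit abelian lifts and quantum LDPC codes.
In {\em Proc.\ ITCS}, 2022.

\bibitem[LZ08]{LZ08}
A.~Lubotzky and E.~Zelmanov.
Dimension expanders.
{\em Journal of Algebra}, 319(2), 2008.

\bibitem[MOP20]{MOP20}
S.~Mohanty, R.~O'Donnell, and P.~Paredes.
Explicit near-Ramanujan graphs of every degree.
In {\em Proc.\ STOC}, 2020.

\bibitem[Pug90]{Pug90}
W.~Pugh.
Skip lists: a probabilistic alternative to balanced trees.
{\em Communications of the ACM}, 33(6), 1990.

\bibitem[Tan84]{Tan84}
R.~M. Tanner.
Explicit concentrators from generalized $N$-gons.
{\em SIAM Journal on Algebraic and Discrete Methods}, 5(3), 1984.

\end{thebibliography}

\end{document}
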